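# Absence of fractional spectral dimensions for non-Pisot substitution Hamiltonians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Schrödinger operators on $\mathbb Z$ generated by a primitive substitution whose inflation factor has another Galois conjugate outside the closed unit disc. For every potential and every coupling, the density of states and almost all spectral measures split into a part of dimension zero and a part of dimension one. At almost every energy the transfer matrices either obey no power-law bound or grow more slowly than every power.

## 1. Introduction

Let $S$ be a primitive substitution on a finite alphabet and let $(\Omega,T)$ be its two-sided subshift. For a locally constant $f:\Omega\to\mathbb R$, define operators in $\ell^2(\mathbb Z)$ by
$$(H_\omega u)(n)=u(n+1)+u(n-1)+f(T^n\omega)u(n),\qquad \omega\in\Omega. \tag{1}$$
They have a common spectrum $\Sigma$. Let $\mu_\omega$ be the spectral measure of $\delta_0$. Its average over the unique invariant probability measure on $\Omega$ is the density of states $N$.

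Most of what is expected of such operators comes from the Sturmian case. Damanik and Lenz [DL] excluded eigenvalues throughout the hull for a class of rotation numbers containing the Fibonacci case. Damanik, Killip and Lenz [DKL] treated all rotation numbers, and for those of bounded density they showed that the spectral measures have positive Hausdorff dimension. For the Fibonacci Hamiltonian, the transfer matrices obey power-law bounds on the spectrum [IT], and the dimension of $N$ lies strictly between $0$ and $1$ at every nonzero coupling [DGY]. At large coupling the latter also holds for almost every rotation number [CQ]. These fractional exponents are the usual meaning of the statement that a quasicrystal is *critical*.

One part of this picture holds for all aperiodic potentials of the form (1): the spectrum has zero Lebesgue measure [Le]. For the finer properties, Luck [Lu1, Lu2] argued on perturbative and scaling grounds that substitutions with large fluctuations should behave differently from the Fibonacci chain. We prove a non-perturbative result of this kind. It shows that criticality is restricted by the arithmetic of the Perron eigenvalue $\theta$ of $S$.

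Put
$$\Sigma_0=\Big\{E\in\Sigma:\ \liminf_{r\to0}\frac{\log N([E-r,E+r])}{\log r}=0\Big\}.$$
By the Vitali covering lemma, $\Sigma_0$ has Hausdorff dimension zero. Let $\Gamma_n(E)$ be the largest norm of a transfer matrix at energy $E$ over at most $n$ consecutive sites, the maximum being taken over the whole hull.

**Theorem 1.** *Suppose that $\theta$ has a Galois conjugate $\theta^*\neq\theta$ with $|\theta^*|>1$, and let $f$ be any locally constant function. For $E\in\Sigma_0$, the sequence $\Gamma_n(E)$ is not polynomially bounded. For $N$-almost every $E\notin\Sigma_0$,*
$$N([E-r,E+r])=r^{1+o(1)},\qquad \sup_{\omega\in\Omega}\mu_\omega([E-r,E+r])\le r^{1-o(1)},\qquad \Gamma_n(E)=n^{o(1)} \tag{2}$$
*as $r\to0$ and $n\to\infty$.*

*Remarks.*

1. The hypothesis says that $\theta$ is neither a Pisot nor a Salem number. An example is $a\mapsto abbb$, $b\mapsto a$. No trace map, symmetry, repetition property or condition on the coupling is needed.
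2. By the results quoted above, the conclusion fails for the Fibonacci substitution.
3. We do not treat Salem numbers. Nor do we decide whether $N(\Sigma\setminus\Sigma_0)$ can be positive for an aperiodic potential satisfying the hypothesis. Corollary 2 gives a criterion that rules this out.
4. The main tool is a Galois conjugate of the Lyapunov exponent. That gap labels lie in $\mathbb Q(\theta)$ goes back to [BBG]. Subleading eigenvectors of the substitution matrix define finitely additive invariant measures [BS] and traces on operator algebras [ST]. Conjugation of the Perron eigenvalue was used for another purpose in [BHM]. Our last step is a quantitative form of Kotani's argument, in the discrete version of [Si].

An $N$-null set is null for all spectral measures of almost every $H_\omega$. Hence the theorem has the following consequence.

**Corollary 1.** *Under the hypothesis of Theorem 1, $N$ is the sum of a measure carried by a set of Hausdorff dimension zero and a measure vanishing on all sets of Hausdorff dimension less than one. For almost every $\omega$, the same is true of every spectral measure of $H_\omega$.*

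Suppose now that $f(\omega)=f(\omega_0)$ depends on one letter, and set
$$A_a(z)=\begin{pmatrix}0&-1\\1&z-f(a)\end{pmatrix}.$$
Extend $a\mapsto A_a$ to a homomorphism $w\mapsto A_w$ on the free group over the alphabet. For a word $w$, the matrix $A_w$ has the same norm as the transfer matrix over $w$.

**Corollary 2.** *Assume in addition that all words $S(a)$ begin with the same letter. Let $\kappa$ be an element of the free group such that $S(\kappa)$ is conjugate to $\kappa$. Then $N$-almost every $E$ with $|\operatorname{tr}A_\kappa(E)|>2$ lies in $\Sigma_0$. In particular, for*
$$a\mapsto adbd,\qquad b\mapsto adbdbd,\qquad c\mapsto adccd,\qquad d\mapsto adcd$$
*and $f(a)+f(c)\ne f(b)+f(d)$, the density of states and almost all spectral measures have Hausdorff dimension zero.*

Section 2 collects estimates valid for every primitive substitution. The conjugate Lyapunov exponent is constructed in Section 3 and estimated near typical energies in Section 4. Theorem 1 and Corollary 2 are proved in Section 5.

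## 2. Basic properties of substitution potentials

Higher block presentations of $S$ are primitive substitutions with the same Perron eigenvalue [Q]. We may therefore assume that $f$ depends on one letter. A word is *legal* if it occurs in $\Omega$. We have $|S^ka|\asymp\theta^k$, and $\Omega$ is *linearly repetitive*: every legal word of length $n$ occurs in every legal word of length at least $Cn$ [DHS]. Constants may depend on $S$, $f$ and on data fixed in the argument at hand.

We use the standard theory of ergodic Schrödinger operators [DF] and of logarithmic potentials [R]. The measure $N$ has no atoms, and its support is $\Sigma$. We write $N(x)=N((-\infty,x])$. The Lyapunov exponent is
$$L(z)=\int\log|z-x|\,dN(x)\ge0 .$$
Lenz [Le] proved that $\Sigma=\{L=0\}$. Thus $L$ is continuous and is the Green function of $\mathbb C\setminus\Sigma$ with pole at infinity. For $z=x+iy$ in the upper half-plane $\mathbb C^+$, put
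$$P(z)=y\,\partial_yL(z)=\int\frac{y^2}{|z-x'|^2}\,dN(x').$$
The functions $L$ and $P$ increase with $y$, while $L/y$ and $P/y^2$ decrease. In particular,
$$\tfrac12N([x-y,x+y])\le P(z)\le L(z), \tag{3}$$
and $L(x+iy)\gtrsim y$ for $x\in\Sigma$, $y\le1$. By Harnack's inequality, $L$ and $P$ change by bounded factors over bounded hyperbolic distances. It follows that $L(z)\lesssim L(E+ir)$ whenever $E\in\mathbb R$ and $|z-E|\le r$.

Let $H_w$ be the finite matrix with potential given by the word $w$, and let $E_j$ be its eigenvalues. For $z\in\mathbb C^+$ define
$$\ell_w(z)=\sum_j\log(z-E_j),\qquad \Pi_w(z)=y\,\partial_y\operatorname{Re}\ell_w(z)=\sum_j\frac{y^2}{|z-E_j|^2}.$$
The difference between $H_{uv}$ and $H_u\oplus H_v$ has rank two and norm one. Also, $1/\det(z-H_w)$ is a resolvent entry up to sign. Hence
$$|\Pi_{uv}-\Pi_u-\Pi_v|\le4, \tag{4}$$
and, for $y\le\frac12$,
$$|\operatorname{Re}(\ell_{uv}-\ell_u-\ell_v)|\lesssim\log(1/y),\qquad \operatorname{Re}\ell_w\ge-\log(1/y). \tag{5}$$

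Let $m_n^+$ and $m_n^-$ be the Weyl functions of $H_\omega$ on $[n+1,\infty)$ and $(-\infty,n-1]$. Then $m^+_{n-1}=A_{\omega_n}m_n^+$, where matrices act as Möbius maps. The quantities
$$g_n^\pm=\log\big(1+y/\operatorname{Im}m_n^\pm\big)$$
have mean $2L(z)$ over $\Omega$ [Si].

Write $\operatorname{dist}$ for the hyperbolic distance in $\mathbb C^+$. The map $A_a(z)$ is the translation by $iy$ followed by the isometry $A_a(x)$. Thus, for $w=\omega_1\cdots\omega_n$, the hyperbolic derivative of $A_w(z)$ at $m_n^+$ is
$$\exp(-g_1^+-\dots-g_n^+)=\sum_{j>n}|\psi(j)|^2\Big/\sum_{j>0}|\psi(j)|^2, \tag{6}$$
where $\psi$ is the solution that is square summable at $+\infty$. For the same reason,
$$\operatorname{dist}\big(A_w(x)m_n^+,\,m_0^+\big)\le g_1^++\dots+g_n^+. \tag{7}$$

Let $\rho(w,z)\le1$ be the hyperbolic Lipschitz constant of $A_w(z)$. It is submultiplicative in $w$. If $|w|\ge2$, then up to isometries on both sides $A_w(z)$ is the map $\zeta\mapsto\rho\zeta$ of the unit disc. So the logarithm of its hyperbolic derivative is $2$-Lipschitz, and its image has diameter $O(\rho)$ when $\rho\le\frac12$.

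**Proposition 2.1.** *Let $w$ be legal and $z,z'\in\mathbb C^+$.*

*(i) $\rho(w,z)\le C\exp(-c|w|P(z))$.*

*(ii) If $|w|\ge C/P(z)$, then $\rho(w,z')\le C\exp\big(-c|w|L(z')+4\operatorname{dist}(z,z')\big)$.*

*(iii) If $\rho(w,z)\le\frac12$, then $|\ell_{uwv}(z)-\ell_{uw}(z)-\ell_{wv}(z)+\ell_w(z)|\lesssim\rho(w,z)$ for all words $u,v$.*

*Proof.* (i) Let $n=|w|$, take any $m_n\in\mathbb C^+$, and put $m_{j-1}=A_{w_j}m_j$. Subtract $m_n$ from the last diagonal entry of $H_w-z$ and call the inverse $G$. Then $\|G\|\le1/y$, and $G$ differs from $(H_w-z)^{-1}$ by rank one. Moreover,
$$y\operatorname{Im}G(j,j)\le \frac{y}{y+\operatorname{Im}m_j}\le\log\Big(1+\frac y{\operatorname{Im}m_j}\Big).$$
Summation gives $\rho(w,z)\le e^{2-\Pi_w}$. Since $\Pi_w/|w|\to P$, (4) shows that for every $n$ some legal word of length $n$ has $\Pi\ge nP-4$. Linear repetitivity now gives (i).

(ii) Choose $n\asymp|w|$ so that $w$ contains all legal words of length $2n$. By (i), we may assume that legal words of length $n$ have $\rho(\cdot,z)\le\frac12$. Choose $\omega$ with $g_1^++\dots+g_n^+\ge2nL(z')$ at the point $z'$, and write $\omega_1\cdots\omega_{2n}=uv$ with $|u|=|v|=n$.

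By the Schwarz–Pick lemma in the energy variable, $A_v(z')\mathbb C^+$ has diameter at most $C+2\operatorname{dist}(z,z')$. At one point of this set the hyperbolic derivative of $A_u(z')$ is at most $e^{-2nL(z')}$. Since its logarithm is $2$-Lipschitz, the required bound holds for $uv$, and hence for $w$.

(iii) We may assume that $u$ and $v$ are nonempty. Let $1/q$ be the last diagonal entry of $(H_u-z)^{-1}$, so that $\operatorname{Im}q<0$. Expanding the determinants, we find that the exponential of the expression in (iii) is
$$\frac{p_1-q}{p_0-q},\qquad p_0=A_w0,\quad p_1=A_wA_v0.$$
This ratio is never negative for $z\in\mathbb C^+$ and tends to $1$ at $i\infty$. The expression is therefore its principal logarithm. Finally, $|p_1-p_0|\lesssim\rho\operatorname{Im}p_0\le\rho|p_0-q|$, and the same holds with $p_0,p_1$ interchanged. ∎

**Proposition 2.2.** *There is $c>0$ such that $L(x+iy^4)\le(1-c)L(x+iy)$ for all $x\in\Sigma$ and all sufficiently small $y$, uniformly in $x$.*

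*Proof.* Put $\eta=y^4$, $z=x+i\eta$ and $G=(H_\omega-z)^{-1}$. Apply Proposition 2.1(ii) with base point $x+i$. There is
$$n\asymp \frac{\log(1/\eta)}{L(z)}\lesssim\frac{\log(1/\eta)}\eta$$
such that $\rho(w,z)\le\eta^{10}$ for all legal words of length $n$. By (6) and its mirror image,
$$\sum_{|j-m|>kn}|G(j,m)|^2\le\eta^{10k-2}\qquad(k\ge1).$$
Since $\|G\|=1/\eta$, the Schur test provides $m$ with $\sum_{|j-m|\le n}|G(j,m)|\gtrsim1/\eta$.

Let $\varphi$ be the restriction of $G\delta_m$ to $|j-m|\le n+1$. Then $\|\varphi\|\gtrsim1/(\eta\sqrt n)$ and $\|(H_\omega-z)\varphi\|\le2$. For small $y$ this gives $\|(H_\omega-x)\varphi\|\le y^{3/2}\|\varphi\|$. The word on $[m-n-2,m+n+2]$ has disjoint occurrences with density $\gtrsim1/n$, so
$$N([x-y^{3/2},x+y^{3/2}])\gtrsim1/n.$$
Consequently
$$L(x+iy)-L(z)\ge\int_{y^{3/2}}^yP(x+is)\frac{ds}s\gtrsim\frac{\log(1/y)}n\gtrsim L(z).\qquad∎$$

## 3. The conjugate Lyapunov exponent

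From now on the hypothesis of Theorem 1 is in force. Write
$$|\theta^*|=\theta^\beta,\qquad 0<\beta<1.$$
Let $q\mapsto q^*$ be the embedding of $\mathbb Q(\theta)$ into $\mathbb C$ that sends $\theta$ to $\theta^*$, and let $d$ be the degree of $\theta$.

The frequencies $r_{ab}$ of the legal two-letter words form the normalized Perron eigenvector of the two-block substitution [Q]. Hence they lie in $\mathbb Q(\theta)$, and $(r^*_{ab})$ is an eigenvector with eigenvalue $\theta^*$. For integers $n_{ab}=O(R)$, $R\ge1$, Liouville's inequality gives
$$q=\sum r_{ab}n_{ab}\ne0\quad\Longrightarrow\quad|q^*|\gtrsim R^{1-d}. \tag{8}$$
Indeed, a fixed multiple of $q$ is a nonzero algebraic integer all of whose conjugates are $O(R)$.

For a function $\Phi$ on legal words, put $\Phi_k(ab)=\Phi(S^k(ab))-\Phi(S^kb)$ and
$$\varepsilon_k(\Phi)=\sup|\Phi(uwv)-\Phi(uw)-\Phi(wv)+\Phi(w)|.$$
The supremum is over legal words $uwv$ in which $w=S^ja$ for some letter $a$ and some $j\ge k$.

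**Lemma 3.1.** *If $\varepsilon_0(\Phi)<\infty$, there are numbers $\langle\Phi\rangle$ and $\langle\Phi\rangle^*$ such that, for every $k$,*
$$\theta^k\langle\Phi\rangle=\sum r_{ab}\Phi_k(ab)+O(\varepsilon_k),\qquad (\theta^*)^k\langle\Phi\rangle^*=\sum r^*_{ab}\Phi_k(ab)+O(\varepsilon_k). \tag{9}$$
*Suppose moreover that $\Phi\ge-D$, that $|\Phi(uv)-\Phi(u)-\Phi(v)|\le D$, and that $\langle\Phi\rangle\lesssim D$. Then*
$$|\Phi(S^ka)|\lesssim\theta^k\langle\Phi\rangle+D,\qquad |\langle\Phi\rangle^*|\lesssim\langle\Phi\rangle^\beta D^{1-\beta}. \tag{10}$$

*Proof.* Write $S(ab)=w_1\cdots w_p$. Removing the blocks $S^kw_i$ from the left one at a time gives
$$\Phi_{k+1}(ab)=\sum_{i\le|Sa|}\Phi_k(w_iw_{i+1})+O(\varepsilon_k).$$
The words $w_iw_{i+1}$ in this sum make up the image of $ab$ under the two-block substitution. Hence consecutive terms of the sequence $(\theta^*)^{-k}\sum r^*_{ab}\Phi_k(ab)$ differ by $O(\theta^{-\beta k}\varepsilon_k)$. Since $\beta>0$, the sequence converges, with the error stated in (9). The unstarred case is the same.

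Under the additional assumptions, $\varepsilon_k\le2D$ and $\Phi_k(ab)=\Phi(S^ka)+O(D)$. Positivity of the $r_{ab}$ gives $\langle\Phi\rangle\ge0$ and the first bound in (10). Then $|\langle\Phi\rangle^*|\lesssim\theta^{-\beta k}(\theta^k\langle\Phi\rangle+D)$, and optimizing in $k$ gives the second. ∎

Taking $\Phi(w)=|w|$ shows that $\sum r_{ab}|S^ka|=\theta^k$. Thus $\langle\Phi\rangle=\lim_{|w|\to\infty}\Phi(w)/|w|$ whenever this limit exists. In particular, $\langle\operatorname{Re}\ell\rangle=L$ and $\langle\Pi\rangle=P$.

**Definition.** The *conjugate Lyapunov exponent* is
$$L^*(z)=\big\langle w\mapsto\log|\det(z-H_w)|\big\rangle^*,\qquad z\notin\mathbb R.$$
It may be complex valued.

**Proposition 3.2.** *The function $L^*$ extends harmonically to $\mathbb C\setminus\Sigma$. Let $\delta(z)$ be the Euclidean distance from $z$ to $\Sigma$. For $0<\delta(z)\le\frac14$,*
$$|L^*(z)|\lesssim L(z)^\beta\big(\log1/\delta(z)\big)^{1-\beta}. \tag{11}$$

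*Proof.* Apply Lemma 3.1 to the number of eigenvalues of $H_w$ in $(-\infty,x]$. This gives a bounded function $N^*(x)$, with convergence uniform in $x$. By (10), its increment over an interval $I$ is $O(N(I)^\beta)$. Its distributional derivative is therefore supported on $\Sigma$. Integration by parts shows that $L^*$ is the logarithmic potential of this distribution, so it is harmonic off $\Sigma$.

By (5) and (10), $|L^*(x+iy)|\lesssim L(x+iy)^\beta(\log1/|y|)^{1-\beta}$ near $\Sigma$. Averaging over the disc of radius $\delta(z)/2$ about $z$ gives (11). ∎

On $\mathbb C^+$ the limits converge locally uniformly. Hence $\langle\Pi\rangle^*=y\,\partial_yL^*$, and $\langle\operatorname{Im}\ell\rangle^*$ is a harmonic conjugate of $L^*$.

## 4. The summability lemma

By (11), the natural size of $L^*$ is $L^\beta$. But $|L^*|$ is subharmonic off the spectrum, whereas $L^\beta$ is strictly superharmonic there. This forces $L^*$ to be much smaller than $L^\beta$ at most scales above a typical point of $\Sigma\setminus\Sigma_0$.

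When $E$ is fixed, we write
$$y=e^{-u},\qquad l(u)=L(E+iy),\qquad p(u)=P(E+iy)=-l'(u).$$
For compact $K\subset\mathbb C^+$ we put $Z_K(u)=\sup_{E+yK}|L^*|$.

**Lemma 4.1.** *For $N$-almost every $E\notin\Sigma_0$ and every compact $K\subset\mathbb C^+$,*
$$\int^\infty \frac{Z_K(u)\,p(u)}{l(u)^{1+\beta}\,(\log1/l(u))^{1-\beta}}\,du<\infty. \tag{12}$$

*Proof.* For $E\in\Sigma$ we have $l(u)=\int_u^\infty p$. Hence $\Sigma\setminus\Sigma_0$ is covered by countably many compact sets
$$F=\{E\in\Sigma:\ L(E+iy)\le y^s\text{ for all }0<y\le s\}.$$
Fix one with $N(F)>0$. Since $N$ has finite logarithmic energy, it does not charge polar sets. Thus $F$ has an equilibrium measure $N_F$ and a Green function $L_F\ge L$. We shall localize by means of the ratio $h=L/L_F$.

*Step 1: Three properties of $h$.* Off $\Sigma$ one has $\Delta(L^2/L_F)=2L_F|\nabla h|^2$. Extended by zero to $\Sigma$, the function $L^2/L_F$ is continuous and subharmonic in $\mathbb C$, and it is at most $L$. Therefore
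$$\int_{\mathbb C\setminus\Sigma}L|\nabla h|^2<\infty. \tag{13}$$

Next, for $N$-almost every $E\in F$ we have $L_F(E)=0$. By differentiation of measures, we also have
$$\sup_{r>0}\frac{N_F([E-r,E+r])}{N([E-r,E+r])}<\infty.$$
The values $L_F(E+iy)$ and $L(E+iy)$ are the integrals of $\frac12\log(1+y^2/(x-E)^2)$ against $N_F$ and $N$. This kernel decreases with $|x-E|$, so
$$\inf_{y>0}h(E+iy)>0\qquad\text{for $N$-almost every }E\in F. \tag{14}$$

Finally, fix $\epsilon>0$. We claim that there is $t_0>0$ such that
$$|L^*(z)|\lesssim L(z)^\beta(\log1/L(z))^{1-\beta}\qquad\text{if }h(z)\ge\epsilon,\quad 0<L(z)\le t_0. \tag{15}$$
Put $r=L(z)^{2/s}$. For small $t_0$, the definition of $F$ shows that $z$ is at distance at least $3r$ from $F$. If $\delta=\delta(z)\ge r$, then (15) follows from (11). Otherwise let $x\in\Sigma$ be nearest to $z$. Harnack's inequality for $L_F$ gives
$$L(x+i\delta)\gtrsim L(z)\ge\epsilon L_F(z)\gtrsim\epsilon L_F(x+ir)\ge\epsilon L(x+ir).$$
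Iterating Proposition 2.2, we obtain $\delta\ge r^{C(\epsilon)}$. Again (11) gives (15).

*Step 2: An area estimate.* Let $W_0(t)=(t/\log(1/t))^{1-\beta}$. After decreasing $t_0$, we have on $(0,t_0]$
$$|W_0'|\lesssim W_0/t,\qquad -W_0''\asymp W_0/t^2.$$
For small $\tau$, let $W$ be $W_0$ times a smooth cutoff that rises on $[\tau,2\tau]$ and falls on $[t_0/2,t_0]$. Let $\chi\ge0$ be smooth, with $\chi=0$ below $\epsilon$ and $\chi=1$ above $2\epsilon$.

The function $\psi=\chi(h)^2W(L)$ is nonnegative and has compact support in $\mathbb C\setminus\Sigma$. Thus $\int|L^*|\Delta\psi\ge0$. To compute $\Delta\psi$, note that $\Delta h=-2\nabla h\cdot\nabla L_F/L_F$ and $\nabla L_F/L_F=\nabla L/L-\nabla h/h$. It follows that
$$\Delta\psi=\chi^2W''(L)|\nabla L|^2+O\Big(\chi\,\frac{W_0(L)}L|\nabla L||\nabla h|+W_0(L)|\nabla h|^2\Big),$$
and $\Delta\psi$ vanishes outside the region in (15). In that region, $|L^*|W_0(L)\lesssim L$. Put
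$$I_\tau=\int_{2\tau<L<t_0/2}\chi^2\,|L^*|\,\frac{W_0(L)}{L^2}|\nabla L|^2.$$
The two cutoff regions contribute $O(1)$ to the corresponding integral, because the coarea formula gives $\int_{t<L<2t}|\nabla L|^2/L=2\pi\log2$. By (13) and the Cauchy–Schwarz inequality,
$$I_\tau\lesssim1+(1+I_\tau)^{1/2},$$
uniformly in $\tau$. Letting $\tau\to0$, we conclude that
$$\int_{h>2\epsilon,\ 0<L<t_0/2}\frac{|L^*|\,|\nabla L|^2}{L^{1+\beta}(\log1/L)^{1-\beta}}<\infty. \tag{16}$$

*Step 3: Passage to vertical rays.* Let $K'\subset\mathbb C^+$ be a compact neighbourhood of $K$. Consider the $E\in F$ for which the infimum in (14) exceeds a fixed positive number. By Harnack's inequality, there is $\epsilon>0$ such that $h>2\epsilon$ on all the sets $E+yK'$. Subharmonicity gives
$$Z_K(u)\lesssim y^{-2}\int_{E+yK'}|L^*|.$$
Insert this in (12), starting from a large value of $u$, and integrate over these $E$ with respect to $N$. For fixed $z$, the pairs $(E,u)$ with $z\in E+yK'$ have $dN\,du$-measure $O(P(z))$. Since $P(z)/\operatorname{Im}z\le|\nabla L(z)|$, Fubini's theorem bounds the result by a multiple of (16). In view of (14), the lemma follows. ∎

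## 5. Absence of fractional dimensions

For fixed $E$, define the rescaled exponents
$$L_u(\zeta)=L(E+e^{-u}\zeta)/l(u).$$
They are positive and harmonic on $\mathbb C^+$, and $L_u(i)=1$. By monotonicity in $|\operatorname{Im}\zeta|$, they are uniformly bounded on bounded subsets of $\mathbb C$.

The density of a set $U\subset(0,\infty)$ means $\lim_{t\to\infty}|U\cap(0,t)|/t$. Call $E$ *flat* if $L_u\to\operatorname{Im}\zeta$ locally uniformly on $\mathbb C^+$ as $u\to\infty$ along a set of density one.

Theorem 1 will follow from three propositions.

**Proposition 5.1.** *Let $E\in\Sigma\setminus\Sigma_0$ satisfy (12) for all $K$. Then there is a set $U$ of density one such that*
$$l(u)\le C_0\,p(u)\quad(u\in U),\qquad Z_K(u)=o(l(u)^\beta)\quad(u\to\infty,\ u\in U) \tag{17}$$
*for every compact $K\subset\mathbb C^+$.*

**Proposition 5.2.** *$N$-almost every $E\notin\Sigma_0$ is flat.*

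**Proposition 5.3.** *Every flat $E$ satisfies (2).*

*Proof of Proposition 5.1.* For large $j$, let $J_j$ be the interval on which $2^{-j-1}<p\le2^{-j}$, and let $T_j$ be its length. Since $|p'|\le2p$, we have $T_j\ge\frac12\log2$. Since $E\notin\Sigma_0$, we have $u\asymp j$ on $J_j$.

*Claim.* There is $T_0$ such that $T_j\ge T_0$ implies
$$\int_{J_j}|L^*(E+ie^{-u})|\,du\gtrsim T_j^2\,2^{-\beta j}. \tag{18}$$

*Proof of the claim.* Take a large constant $R$ and choose $k$ with $\theta^k\asymp R2^j$. For $u\in J_j$, Proposition 2.1(i), (iii) and Cauchy's estimate give $\varepsilon_k(\Pi)\lesssim e^{-cR}$.

Let $w$ be one of the words $S^k(ab)$, $S^kb$. By (4) and (10), $\Pi_w=O(R)$ on $J_j$. Write $\Pi_w=\sum\pi_i$ with $\pi_i=(1+e^{2u}(E_i-E)^2)^{-1}$. Then
$$-\partial_u\Pi_w=2\sum\pi_i(1-\pi_i)\ge\min_{n\in\mathbb Z}|\Pi_w-n|.$$
So $\Pi_w$ is monotone, and it is within $R^{-d}$ of an integer outside a subset of $J_j$ of measure $O(R^{d+1})$. If $T_j$ is large in terms of $R$, there is therefore an interval $J\subset J_j$ of length at least $c(R)T_j$ on which each $\Pi_w$ stays within $R^{-d}$ of a fixed integer.

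By (9), on $J$ we have
$$\theta^kp=q+O(R^{-d}),\qquad -(\theta^*)^k\,\partial_uL^*(E+ie^{-u})=q^*+O(R^{-d}),$$
where $q=\sum r_{ab}n_{ab}$ with fixed integers $n_{ab}=O(R)$. Since $\theta^kp\asymp R$, we have $q\neq0$. By (8), we can fix $R$ so large that the last error is at most $|q^*|/2$. The derivative of $L^*$ along $J$ then has a component of size $\gtrsim2^{-\beta j}$ in a fixed direction. This proves (18).

Call $j$ *regular* if $T_j\ge T_0$ and $T_{j+i}\le(3/2)^iT_j$ for all $i\ge0$. For such $j$ and $u\in J_j$,
$$2^{-j-1}\le l(u)\le\sum_{i\ge0}2^{-j-i}T_{j+i}\le4\cdot2^{-j}T_j.$$
By (18), the interval $J_j$ contributes $\gtrsim(T_j/j)^{1-\beta}$ to (12) with $K=\{i\}$. Hence $\sum T_j/j$ converges over the regular indices.

For any $j$ with $T_j\ge T_0$, choose $j'\ge j$ maximizing $(2/3)^{j'}T_{j'}$. This is possible because $T_{j'}=O(j')$. Then $j'$ is regular and $T_j\le(2/3)^{j'-j}T_{j'}$. Writing $T_j^+=T_j\mathbf 1_{\{T_j\ge T_0\}}$, we obtain
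$$\sum_jT_j^+/j<\infty.$$

Put $b_j=\sum_{i\ge0}2^{-i}T^+_{j+i}$. Then $\sum b_j/j<\infty$, and therefore $\sum_{b_j>1}T_j/j<\infty$. By Kronecker's lemma, the union of the $J_j$ with $b_j>1$ has density zero. On the union $U_1$ of the other $J_j$ we have $l\le(4T_0+2)p$.

Since $\log(1/l)\le u+C$, (12) now implies
$$\int_{U_1}\frac{Z_K}{l^\beta}\,\frac{du}u<\infty.$$
Thus $Z_K/l^\beta\to0$ along a set of density one. A diagonal argument over an exhaustion of $\mathbb C^+$ by compact sets gives $U$. ∎

*Proof of Proposition 5.2.* Let $E$ and $U$ be as in Proposition 5.1.

*Step 1: A limit along $U$ has at most one gap.* Suppose that $u_n\in U$, $u_n\to\infty$, and $L_{u_n}\to L_\infty$ on $\mathbb C^+$. Put $y_n=e^{-u_n}$ and $t_n=l(u_n)$. Extend $L_\infty$ by symmetry, and to $\mathbb R$ by vertical limits. The measures $\nu_n(B)=N(E+y_nB)/t_n$ converge vaguely to $\nu=\Delta L_\infty/2\pi$.

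Let $B_1,B_2\subset\mathbb R$ be bounded sets of positive Lebesgue measure on which $L_\infty$ is bounded below by a positive constant, with $\sup B_1<\inf B_2$. We claim that
$$\nu\big((\sup B_1,\inf B_2)\big)=0. \tag{19}$$

Take $R$ large, put $\eta=R^{-d-2}$, and choose $k$ with $\theta^k\asymp R/t_n$. Implied constants below do not depend on $R$ or $n$. For each of the words $S^k(ab)$, $S^kb$, the rescaled eigenvalues $e_i=(E_i-E)/y_n$ satisfy
$$\sum_i(1+e_i^2)^{-1}=O(R),$$
by (10). We can thus choose $x_1\in B_1$ and $x_2\in B_2$ at distance $\gtrsim1/R$ from all of them. Put
$$z_1=E+y_n(x_1+i\eta),\qquad z_2=E+y_n(x_2+i\eta),\qquad \Phi(w)=\tfrac1\pi\operatorname{Im}\big(\ell_w(z_1)-\ell_w(z_2)\big).$$

An eigenvalue contributes to $\pi\Phi(w)$ the angle under which the segment $[x_1+i\eta,x_2+i\eta]$ is seen from $e_i$. This angle is
$$\pi\mathbf 1_{[x_1,x_2]}(e_i)+O\big(\eta R/(1+e_i^2)\big).$$
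Hence $\Phi_k(ab)=n_{ab}+O(R^{-d})$ with integers $n_{ab}=O(R)$.

For large $n$, both $L(z_1)$ and $L(z_2)$ are $\gtrsim t_n$. Also $P(E+iy_n)\asymp t_n$ by (17). Proposition 2.1(ii), (iii) therefore give
$$\varepsilon_k(\Phi)\lesssim\eta^{-C}e^{-cR}\lesssim R^{-d}.$$
With $q=\sum r_{ab}n_{ab}$, formula (9) becomes
$$\theta^k\langle\Phi\rangle=q+O(R^{-d}),\qquad(\theta^*)^k\langle\Phi\rangle^*=q^*+O(R^{-d}).$$

Now $\pi\langle\Phi\rangle^*$ is an increment of a harmonic conjugate of $L^*$. By (17), it is $o(t_n^\beta)$ as $n\to\infty$ with $R$ fixed. So $q^*=O(R^{-d})$ for large $n$. If $R$ is large, (8) forces $q=0$. All the angles are positive, and they are bounded below on $[x_1,x_2]$. Hence
$$\nu_n([x_1,x_2])\lesssim\langle\Phi\rangle/t_n\lesssim1/R.$$
Letting $n\to\infty$ and then $R\to\infty$ proves (19).

Let $G$ be the smallest open interval, possibly empty or unbounded, outside which $L_\infty=0$ almost everywhere on $\mathbb R$. By (19), $\nu(G)=0$, so $L_\infty$ is harmonic across $G$. Being locally bounded, it vanishes continuously on $\mathbb R\setminus G$. The positive symmetric harmonic functions with these properties are found by mapping the domain onto a half-plane or a strip. Up to normalization, $L_\infty$ is
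$$|\operatorname{Im}\zeta|,\qquad\big|\operatorname{Im}\sqrt{(\zeta-e)(\zeta-e')}\big|,\qquad\big|\operatorname{Im}\sqrt{\pm(\zeta-e)}\big|,\qquad\text{or}\qquad1, \tag{20}$$
according as $G$ is empty, bounded, a half-line, or $\mathbb R$.

*Step 2: An isolated gap is rarely seen.* Let $\Lambda_j=\{N(x):x\in\mathbb R,\ L(x)\ge2^{-j}\}$. This is a finite subset of $[0,1]$. Given positive integers $R_0,m$ with $2^m\ge R_0$, let $D_j$ be the set of points within $R_02^{-j}$ of an endpoint of a component of $[0,1]\setminus\Lambda_j$ of length at least $2^{m-j}$.

A dyadic interval of length $2^{m-j}$ contains only $O(R_0)$ dyadic intervals of length $2^{-j}$ that meet $D_j$. Apply the strong law for bounded martingale differences along each residue class of $j$ modulo $m$. For Lebesgue-almost every $\phi$, we get that
$$\{j:\phi\in D_j\}\text{ has upper density }O(R_02^{-m}). \tag{21}$$
The map $E\mapsto N(E)$ carries $N$ to Lebesgue measure. So we may assume that (21) holds at $\phi=N(E)$ for all $R_0$ and $m$.

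Fix an open neighbourhood $\mathcal V$ of $\operatorname{Im}\zeta$ in the topology of locally uniform convergence. Let $U'=\{u\in U:L_u\notin\mathcal V\}$, and consider a limit $L_\infty$ along $U'$.

The normalized functions (20) tend to $\operatorname{Im}\zeta$ when $G$ shrinks to a point or escapes to infinity. They tend to $1$ when $G$ exhausts $\mathbb R$, and this is prevented by $\partial_yL_\infty(i)\ge1/C_0$. Thus there are $c_1,C_1>0$, depending only on $\mathcal V$ and $C_0$, with the following properties:

- $G$ has an endpoint $e\in[-C_1,C_1]$;
- $L_\infty\ge2c_1$ on a subinterval of $G\cap[-C_1,C_1]$.

For large $n$, that subinterval contains a point $x_n$ with $L_{u_n}(x_n)\ge c_1$. Otherwise local boundedness and the maximum principle would give $L_\infty\le c_1$ in its interior.

On the other side of $e$ lies a half-line of infinite $\nu$-measure on which $L_\infty=0$. By monotonicity in $\operatorname{Im}\zeta$, the functions $L_{u_n}$ tend to zero uniformly on compact parts of this half-line.

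Let $j(u)$ be the least integer with $2^{-j(u)}\le c_1l(u)$, and fix $m$. For large $n$, the two preceding observations produce a component of $[0,1]\setminus\Lambda_{j(u_n)}$ of length at least $2^{m-j(u_n)}$. It has an endpoint between $N(E+y_nx_n)$ and $N(E+y_ne)$. By (3), both numbers are within $O(C_1t_n)$ of $N(E)$.

Every sequence in $U'$ tending to infinity has a subsequence to which this applies. Hence there is $R_0$, independent of $m$, such that $N(E)\in D_{j(u)}$ for all sufficiently large $u\in U'$.

By (17), each set $\{u\in U:j(u)=j\}$ has measure at most $C_0\log2$. Also $j(u)=O(u)$. So (21) bounds the upper density of $U'$ by $O(R_02^{-m})$. Since $m$ is arbitrary, this density is zero. A diagonal argument over a countable base of neighbourhoods $\mathcal V$ shows that $E$ is flat. ∎

*Proof of Proposition 5.3.* Put
$$M_n^\pm=m_n^\pm+\tfrac12(z-f(\omega_n)),\qquad d_n=\operatorname{dist}\big(M_n^+,-\overline{M_n^-}\big),\qquad g_n=g_n^++g_n^-.$$

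*Claim.* For every $\epsilon\in(0,1)$ there is $\eta>0$ such that $P(z)\ge(1-\eta)L(z)$ implies $g_0+d_0<\epsilon$ for **all** $\omega\in\Omega$.

*Proof of the claim.* The diagonal Green function is $G(n,n)=-1/(M_n^++M_n^-)$. Let $s^\pm=y/\operatorname{Im}M_n^\pm$, so that $g_n^\pm=2\operatorname{artanh}(s^\pm/2)$. A direct calculation gives
$$Q_n:=g_n-4y\operatorname{Im}G(n,n)=(g_n^+-s^+)+(g_n^--s^-)+(s^++s^-)\tanh^2(d_n/2).$$
In particular,
$$Q_n\gtrsim g_n\min\{1,(g_n+d_n)^2\}.$$
The mean of $Q_n$ is $4(L-P)$. The recursions for $m^\pm$ show that passing from $n$ to $n-1$ moves $M^+$ and $-\overline{M^-}$ by a common isometry and by translations through $\pm iy/2$. Hence
$$|d_n-d_{n-1}|\le g_n+g_{n-1}.$$

Suppose that $g_0+d_0\ge\epsilon$ for some $\omega$. Let $n\ge0$ be minimal with $g_0+\dots+g_n\ge\epsilon/8$. By Proposition 2.1(i), $n=O(1/P)$. For $0\le j\le n$ we have $g_j+d_j\ge3\epsilon/4$, and so
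$$Q_0+\dots+Q_n\gtrsim\epsilon^3.$$

If $\omega'$ agrees with $\omega$ on $[-C_\epsilon/P,C_\epsilon/P]$, then its Weyl functions at these sites are within hyperbolic distance $\epsilon/100$ of those of $\omega$. This follows from Proposition 2.1(i) and its mirror image. The same lower bound therefore holds for $\omega'$, with a smaller constant. By linear repetitivity, the mean of $Q$ is at least $c(\epsilon)P$. Thus $L-P\ge c(\epsilon)P/4$, which proves the claim.

Now let $E$ be flat, and let $u\to\infty$ along the corresponding set of density one. Then $P/L\to1$ on $E+yK$ for each compact $K\subset\mathbb C^+$. By the claim, $g_0$ and $d_0$ tend to zero there, uniformly in $\omega$.

Take any sequence of such $u$ and any sequence of $\omega$. Compose $M_0^+(E+y\zeta)$ and $-\overline{M_0^-(E+y\zeta)}$ with a common real Möbius isometry that sends $M_0^+(E+iy)$ to $i$. Along a subsequence the two functions converge, and their limits coincide. One limit is holomorphic and the other antiholomorphic, so they are constant. We conclude that
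$$\text{the hyperbolic diameter of }M_0^+(E+yK)\text{ tends to zero, uniformly in }\omega. \tag{22}$$

The hyperbolic speed of the curve $u\mapsto M_0^+(E+ie^{-u})$ is always at most one, by Schwarz–Pick. By (22), it tends to zero along a set of density one, uniformly in $\omega$. Integration gives $\operatorname{dist}(M_0^+(E+iy),i)=o(\log1/y)$. Consequently
$$\sup_\omega\operatorname{dist}\big(m_0^+(E+iy),i\big)=o(\log1/y)\qquad(y\to0). \tag{23}$$

The three assertions in (2) follow. First, $-l'/l=p/l\in[0,1]$ tends to one along a set of density one, so $L(E+iy)=y^{1+o(1)}$. Along that set $N([E-y,E+y])\asymp L(E+iy)$, because the rescaled measures converge to $dx/\pi$. Monotonicity gives the first assertion at all scales.

Second, by (23),
$$\mu_\omega([E-y,E+y])\le2y\operatorname{Im}G(0,0)\le 2y/\operatorname{Im}m_0^+\le y^{1-o(1)}.$$

Third, take $y=n^{-2}$. By (23), the right side of (7) is $O(1)$ for all legal words of length at most $n$. For these words, (7) and (23) give
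$$2\log\|A_w(E)\|=\operatorname{dist}(A_w(E)i,i)=o(\log n).\qquad∎$$

*Proof of Theorem 1.* Propositions 5.2 and 5.3 give (2). For the remaining assertion, suppose that $\Gamma_n(E)\le Cn^\gamma$. Expanding the matrix product in powers of $y$ gives $\Gamma_n(E+iy)\le2Cn^\gamma$ when $yn^{1+\gamma}$ is sufficiently small. For such $y$ we have $L(E+iy)\lesssim(\log n)/n$. Hence $L(E+iy)$ is bounded by a positive power of $y$, and (3) shows that $E\notin\Sigma_0$. ∎

*Proof of Corollary 2.* By Proposition 5.2, it suffices to show that $|\operatorname{tr}A_\kappa(E)|\le2$ at every flat $E$. Fix a large $R$ and a small $\eta$. Let $y\to0$ along the scales used in (22), and choose $k$ with $\theta^k\asymp R/P(E+iy)$.

In a sequence $S^k(\omega)$, consider the Weyl functions $m^+$ of the half-lines that begin at a block boundary. These half-lines share a prefix of length $\gtrsim\theta^k$. By Proposition 2.1(i), their Weyl functions at $E+iy$ are within $O(e^{-cR})$ of one another. By (22) and $g_0\to0$, their values at $E+i\eta y$ lie within $O(e^{-cR})+o(1)$ of a single point $\zeta_0$.

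Each block $S^ka$ has frequency $\gtrsim\theta^{-k}$. So, at the energy $E+i\eta y$, some occurrence of it has
$$\sum g_j^+\lesssim\theta^kL(E+i\eta y)\lesssim\eta R.$$
By (7), each isometry $A_{S^ka}(E)$ moves $\zeta_0$ by $O(\eta R+e^{-cR})+o(1)$. The same is then true of $A_{S^k\kappa}(E)$, which is conjugate to $A_\kappa(E)$. This displacement can be made arbitrarily small, so $A_\kappa(E)$ is not hyperbolic.

In the example, the characteristic polynomial is the irreducible polynomial $x^4-7x^3+13x^2-7x+1$. Two of its roots are $\theta\approx4.39$ and $\theta^*\approx1.84$. Free cancellation shows that $S$ fixes
$$\kappa=ab^{-1}cd^{-1}\,a^{-1}bc^{-1}d.$$
With $\alpha=f(a)-f(b)+f(c)-f(d)$, we find
$$A_\kappa(E)=\begin{pmatrix}1&0\\ \alpha&1\end{pmatrix}\begin{pmatrix}1&\alpha\\0&1\end{pmatrix}.$$
Its trace is $2+\alpha^2>2$ at every energy. ∎
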